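# Beyond the Weyl barrier for L-functions of degree two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every holomorphic or weight zero Maass newform $f$ we prove $\int_0^T|L(\frac12+it,f)|^6dt\ll_f T^{2-\delta}$, with an absolute $\delta>0$. In particular $L(\frac12+it,f)\ll_f t^{1/3-\delta}$. The main tool is a bound for bilinear exponential sums over arbitrary well-distributed sets, with phases of arbitrary polynomial size. The same tool improves the Iwaniec–Sarnak exponent $5/12$ for the sup norm of Hecke–Maass forms on compact arithmetic surfaces.

## 1. Introduction

Topacogullari [To] evaluates the mean square of the degree two $L$-function $L(s,\chi_1)L(s,\chi_2)$ with error $O(T^{2/3+\varepsilon})$. The same exponent appears in Good's theorem for cusp forms [Go]. It marks the Weyl barrier, whose two standard expressions in degree two are
$$L(\tfrac12+it)\ll t^{1/3+\varepsilon},\qquad \int_0^T|L(\tfrac12+it)|^6\,dt\ll T^{2+\varepsilon}.\tag{1.1}$$
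The second bound implies the first. With the mean square, it also gives the bound $T^{3/2+\varepsilon}$ for the fourth moment.

When $L$ factors, methods of degree one go further. For $\zeta^2$, the second bound in (1.1) is Heath-Brown's twelfth moment [HB], recently improved by de Faveri and Pandey [dFP]. A proof of the Riemann hypothesis for Dirichlet $L$-functions has since been announced (see [Ba]). To my knowledge these developments do not reach a general cusp form, such as Ramanujan's $\Delta$. They are not used here.

For cusp forms the following was known.

* The first bound in (1.1) is due to Good [Go] and Meurman [Me] at level one, and to Booker, Milinovich and Ng [BMN] for holomorphic forms of any level.
* The second is due to Jutila [Ju] at level one, and to Pearce-Crump [PC] for holomorphic forms of any level.
* A pointwise sub-Weyl bound at level one was announced in [HMSS]. I have not been able to confirm the status of that preprint, and I do not use it.

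We improve all three exponents at every level.

**Theorem 1.** *There is an absolute $\delta>0$ with the following property. Let $f$ be a primitive cusp form of any level and nebentypus, either holomorphic or a Maass form of weight zero. Then, for $T\ge1$,*
$$\int_{-T}^T|L(\tfrac12+it,f)|^6dt\ll_f T^{2-\delta},\qquad \int_{-T}^T|L(\tfrac12+it,f)|^4dt\ll_f T^{3/2-\delta},$$
*and $L(\frac12+it,f)\ll_f(1+|t|)^{1/3-\delta}$.*

The method also applies to sup norms. Let $\mathcal O$ be a maximal order in an indefinite quaternion division algebra over $\mathbb Q$, and let $\Gamma$ be its group of norm one units. Let $\phi$ be an $L^2$-normalised Hecke–Maass form on $\Gamma\backslash\mathbb H$ with eigenvalue $\frac14+T^2$, where $T\ge1$. The best known bound has been $\|\phi\|_\infty\ll T^{5/12+\varepsilon}$, proved by Iwaniec and Sarnak [IS] in 1995.

**Theorem 2.** *There is an absolute $\delta>0$ such that $\|\phi\|_\infty\ll_\Gamma T^{5/12-\delta}$.*

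The constants $\delta$ are effective but very small. I do not improve the error term $T^{2/3+\varepsilon}$ in the mean square itself.

Both theorems rest on one estimate. Call a measure $\mu$ on $\mathbb R^\nu$ **$\rho$-spread** if $\mu(Q)\le|Q|$ for every half-open axis-parallel cube $Q$ of side at least $\rho$. For a function $\Phi(x,y)$ of $x,y\in\mathbb R^\nu$ put
$$\mathcal D_J\Phi=\det\big(\partial_{x_1}^i\partial_{y_1}^j\Phi\big)_{1\le i,j\le J}.$$

**Theorem 3.** *Given $\nu\ge1$ and $0<\kappa\le\frac12$, there are integers $J,n_0$ and a number $\delta_0>0$ with the following property. Let $X\ge1$. Let $\Phi$ be real and smooth on $[0,1]^{2\nu}$, with all derivatives of orders $1,\dots,n_0$ bounded by $1$, and with $|\mathcal D_J\Phi|\ge X^{-\delta_0}$. Let $\mu_1,\mu_2$ be $X^{-\kappa}$-spread measures on $[0,1)^\nu$, and let $|u_1|,|u_2|\le1$. Then*
$$\mathcal B:=\iint u_1(x)u_2(y)e^{iX\Phi(x,y)}\,d\mu_1(x)\,d\mu_2(y)\ll_{\nu,\kappa}X^{-\delta_0}.$$

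Here $\kappa$ may be arbitrarily small. The measures may therefore live on far fewer than $X^{1/2}$ points, and these points need no arithmetic structure.

**Method and credits.** The proof of Theorem 3 begins like Vinogradov's method. It replaces the mean value theorem by a multiscale entropy argument of a kind familiar in fractal geometry.

For Theorem 1 we apply Jutila's Farey dissection to the boundary distribution of $f$, and then use Halász–Montgomery duality. Estimating the resulting Gram matrix by absolute values gives exactly (1.1), so any further power saving suffices. For short sums the saving comes from van der Corput's method, in the spirit of [HMQ]. For long sums it comes from Theorem 3. For Theorem 2 we use the amplifier of [IS].

**Conventions.** We write $e(x)=e^{2\pi ix}$. "Negligible" means $O(T^{-N})$ for every $N$. We use stationary phase and the following standard bounds ([St, Ch. VIII], [Ti, Theorem 5.13]).

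* **(V1)** If $|g^{(j)}|\ge\lambda$ on an interval and $j\ge2$, then $\int we^{ig}\ll\lambda^{-1/j}(\|w\|_\infty+\|w'\|_1)$.
* **(V2)** If a real polynomial $p$ of degree at most $n$ has a nonconstant coefficient of size at least $\lambda$, then $\int_{[-1/2,1/2]^\nu}e^{ip}\ll\lambda^{-1/n}$.
* **(V3)** If $\lambda\le|g^{(r)}|\le h\lambda$ on an interval of length at most $N$, where $N\geq 1$ and $r\ge2$, then
$$\sum_n e^{ig(n)}\ll hN\lambda^{1/(2^r-2)}+N^{1-2^{2-r}}\lambda^{-1/(2^r-2)}.$$

## 2. Proof of Theorem 3

Put $\rho=X^{-\kappa}$ and $C_0=(1+2/\kappa)^\nu$. Choose $J$ with $\kappa(J-1)\ge C_0+2$, and set
$$n=8J,\qquad n_0=n+1,\qquad \delta_0=\kappa/(16n^2J^2).$$
We may assume that $X$ is large.

**Step 1: a random phase.** Let $\mathbb P=\mu_2^{\otimes 2J^2}$, a measure of mass at most $1$, and put
$$\phi(x)=X\sum_{l=1}^{2J^2}(-1)^l\Phi(x,y^{(l)}).$$
Applying Hölder's inequality in $x$ and expanding the power gives
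$$|\mathcal B|^{2J^2}\le\int\Big|\int e^{i\phi}d\mu_1\Big|\,d\mathbb P.\tag{2.1}$$

**Step 2: the phase has large entropy.** We claim that for all $x^0\in[0,1]^\nu$ and $z\in\mathbb R^J$,
$$\mathbb P\big\{|\partial_{x_1}^i\phi(x^0)-z_i|\le X^{1/2}\text{ for }1\le i\le J\big\}\ll X^{-C_0-2}.\tag{2.2}$$

Let $F(y)=(\partial^i_{x_1}\Phi(x^0,y))_{1\le i\le J}$ and $M=X^{\delta_0}$. For $\xi\in\mathbb R^J$, the determinant condition gives
$$\max_{1\le j\le J}|\partial_{y_1}^j(\xi\cdot F)|\gg|\xi|/M$$
at every point. Fix the other coordinates, and cut the range of $y_1$ into $O(M)$ intervals of length $O(1/M)$, on each of which a single $j$ works. Use (V1), or integrate by parts if $j=1$. This gives
$$\int_{[0,1]^\nu}e^{i\xi\cdot F}dy\ll\min(1,M^2|\xi|^{-1/J}).$$

By Fourier inversion, under Lebesgue measure the vector $\sum_l(-1)^lF(y^{(l)})$ has density $O(M^{2J^2})$. Now $F$ is Lipschitz and $\mu_2$ is $\rho$-spread. Hence this vector lies in any given ball of radius $O(\rho)$ with $\mathbb P$-measure $\ll M^{2J^2}\rho^J\le\rho^{J-1}$. Since $X^{-1/2}\le\rho$, this proves (2.2).

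**Step 3: a tree of cubes.** Partition $[0,1)^\nu$ into cubes of side $r_0\asymp X^{-1/(4J)}$, and fix one of them, $Q_0$. On $Q_0$, replace $\phi$ by its Taylor polynomial $p$ of degree $n$ at the centre. The error is $O(X^{-1})$. From now on we regard $\mathbb P$ as a measure on polynomials modulo constants.

Take an integer $Z\asymp X^{\kappa/(4n)}$. Subdivide $Q_0$ repeatedly into cubes of sides $r_i=r_0Z^{-i}$, stopping at the first $m$ with $r_m\le\rho^{1/2}$. Then $m\ll1$ and $Z^m\le X$.

For a cube $Q$ of side $r$ and centre $x_Q$, define
$$\|p\|_Q=\max_{1\le|\alpha|\le n}r^{|\alpha|}|\partial^\alpha p(x_Q)|,\qquad \pi_Q(p,\lambda)=\mathbb P\{p':\|p'-p\|_Q\le\lambda\}.$$
If $Q'$ is a child of $Q$, Taylor's formula gives $\|\cdot\|_Q\ll Z^n\|\cdot\|_{Q'}$. Therefore
$$\pi_{Q'}(p,Z)\le\pi_Q(p,Z^{n+2}).\tag{2.3}$$
Call a cube $Q$ of generation less than $m$ **good for $p$** if
$$\pi_Q(p,Z)\le Z^{-1}\pi_Q(p,Z^{n+2}).$$

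**Step 4: good cubes give cancellation.** We claim that
$$\int_{\{p:\ Q\text{ good for }p\}}\Big|\int_Qe^{ip}d\mu_1\Big|\,d\mathbb P\ll Z^{-1/(2n)}|Q|.\tag{2.4}$$

Cover the space of polynomials by $\|\cdot\|_Q$-balls $\mathcal U$ of radius $Z^{n+2}$ whose doubles have bounded overlap. Fix one such ball, with centre $p_0$. Put $\omega=\mathbb P(2\mathcal U)$, and let $\mathcal G$ be the set of $p\in\mathcal U$ for which $Q$ is good. For suitable unimodular $a(p)$, the contribution of $\mathcal G$ to (2.4) is at most $\int_Q|E|\,d\mu_1$, where
$$E(x)=\int_{\mathcal G}a(p)e^{i(p-p_0)(x)}d\mathbb P.$$

On $Q$ we have $|\nabla E|\ll\omega Z^{n+2}/r$, and $Z^{n+2}\rho/r\le Z^{-1}$. Splitting $Q$ into cubes of side between $\rho$ and $2\rho$, we obtain
$$\int_Q|E|\,d\mu_1\ll\int_Q|E|\,dx+\omega Z^{-1}|Q|.$$

Now expand $\int_Q|E|^2dx$ as an integral over pairs $p,p'\in\mathcal G$. By goodness, the pairs with $\|p-p'\|_Q\le Z$ have measure at most $\omega^2/Z$. For all other pairs, (V2) gives $\int_Qe^{i(p-p')}dx\ll Z^{-1/n}|Q|$. Cauchy–Schwarz therefore gives
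$$\int_Q|E|\,d\mu_1\ll\omega Z^{-1/(2n)}|Q|.$$
Summing over the balls proves (2.4).

**Step 5: good cubes are almost always present.** Fix a chain $Q_0\supset Q_1\supset\dots\supset Q_m$, and suppose that none of $Q_0,\dots,Q_{m-1}$ is good for $p$. Since $Zr_0^{-J}\le X^{1/2}$, (2.3) and (2.2) give
$$\pi_{Q_m}(p,Z)\le Z^m\pi_{Q_0}(p,Z)\ll X^{-C_0-1}.\tag{2.5}$$

On the support of $\mathbb P$ we have $r_m^{|\alpha|}\partial^\alpha p(x_{Q_m})\ll X\rho^{|\alpha|/2}$. This is $O(1)$ for all but at most $C_0$ indices $\alpha$. So the support is covered by $O(X^{C_0})$ sets of $\|\cdot\|_{Q_m}$-diameter at most $Z$. Each such set that contains a $p$ satisfying (2.5) has measure $O(X^{-C_0-1})$. These $p$ therefore have total measure $O(X^{-1})$.

For each $p$, partition $Q_0$ into its maximal good cubes and the cubes of generation $m$ with no good ancestor. By (2.4) and the last paragraph,
$$\int\Big|\int_{Q_0}e^{ip}d\mu_1\Big|\,d\mathbb P\ll(mZ^{-1/(2n)}+X^{-1})|Q_0|.$$
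Sum over $Q_0$ and use (2.1). ∎

We shall use the theorem in the following form.

**Corollary 4.** *Given $\nu$ and $\kappa$, there are $J,n_0,C,\delta_0>0$ with the following property. Let $U_1,U_2$ be cubes with sides in $[\Lambda^{-1},1]$. Suppose that on $U_1\times U_2$ the derivatives of $\Phi$ of orders $1,\dots,n_0$ are bounded by $\Lambda$, and that $|\mathcal D_J\Phi|\ge\Lambda^{-1}$. If $\mu_i$ is a measure on $U_i$ and $\mu_i/\Lambda$ is $X^{-\kappa}$-spread, then $\mathcal B\ll\Lambda^CX^{-\delta_0}$.*

*Proof.* If $\Lambda$ exceeds a small fixed power of $X$, the trivial bound $\Lambda^2$ suffices for large $C$. Otherwise rescale $U_i$ to the unit cube, replace $(X,\Phi,\mu_i)$ by $(\Lambda X,\Phi/\Lambda,\mu_i/\Lambda)$, and apply Theorem 3 with $\kappa/2$. ∎

## 3. From large values to a Gram matrix

Let $f$ have level $q$ and Hecke eigenvalues $\lambda(n)$. Implied constants may depend on $f$, but exponents never do. Fix a smooth $w$ supported in $[1,2]$. For $\frac12\le Y\ll T$ put
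$$S(t)=\sum_n\lambda(n)n^{-1/2+it}w(n/Y).$$

**Proposition 5.** *Let $\mathcal T\subset[T,2T]$ be a $1$-separated set of $R$ points at which $|S(t)|\ge V\ge1$. Then $R\ll T^{2-\delta}V^{-6}$ for an absolute $\delta>0$.*

This implies Theorem 1, as follows. For $t\asymp T$, Harcos's approximate functional equation [H1] gives
$$|L(\tfrac12-it,f)|\le2\Big|\sum_n\lambda(n)n^{-1/2+it}g(n/\sqrt{\mathcal C})\Big|+O(1).$$
Here $\mathcal C\asymp T^2$, and $g$ is a fixed smooth function equal to $1$ near $0$ and vanishing on $[2,\infty)$.

A partition of unity and Mellin inversion bound this by $O(1)$ plus $O(\log T)$ integrals $\int|S(t+v)|(1+|v|)^{-100}dv$. After decreasing $\delta$, Proposition 5 gives the sixth moment bound and, taking $R=1$, the pointwise bound. Replacing $f$ by $\bar f$ handles the other sign of $t$. The fourth moment bound follows by Cauchy–Schwarz from the mean square bound $T^{1+\varepsilon}$.

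### 3.1 Three known inputs

**Local mean square.** By Rankin–Selberg, $\sum_{n\le x}|\lambda(n)|^2\ll x$. Suppose that $g$ is supported in $[Y,2Y]$, that $g^{(j)}\ll(P/Y)^j$ with $P\geq1$, and that $0<|h|\le Y$. Then [H2, Theorem 1] gives
$$\sum_n\lambda(n)\overline{\lambda(n+h)}g(n)\ll P^{11/10}Y^{9/10+\varepsilon}.$$

Integrate $|S|^2$ against a band-limited majorant of an interval of length $T_1=T^{39/40}$ at height $\asymp T$. Only shifts $h\ll Y/T_1$ occur, and $P\ll T/T_1$. The integral is therefore
$$\ll T_1+(T/T_1)^{11/10}T^{9/10+\varepsilon}\ll T_1.$$
The same bound holds for the derivative of $Y^{-it}S(t)$. By the Sobolev inequality, there is $R_0\ll TV^{-2}$ such that
$$\text{every interval of length }T'\ge T^{39/40}\text{ contains at most }R_0T'/T\text{ points of }\mathcal T.\tag{3.1}$$
In particular $R\le R_0$.

**Huxley's large values theorem** [IK, Corollary 9.9] gives
$$R\ll T^\varepsilon(YV^{-2}+TYV^{-6}).\tag{3.2}$$

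**Boundary distributions.** Let $k$ be the weight if $f$ is holomorphic. If $f$ is a Maass form with eigenvalue $\frac14+r^2$, put $k=1+2ir$. In both cases $\sigma=\Re k>0$.

There is a distribution $\tau=\sum_{n\ne0}c(n)e(nx)$ with $c(n)=\lambda(n)n^{(k-1)/2}$ for $n>0$. For each $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\mathbb Z)$, it satisfies
$$\tau(\gamma u)(cu+d)^{-k}=\tau_\gamma(u)=\sum_{n\neq0}c_\gamma(n)e(nu/q)\qquad\text{on }cu+d>0.\tag{3.3}$$
Here $\tau_\gamma$ is the distribution attached to the cusp form $f|\gamma$, so it depends only on $\gamma\bmod q$.

For holomorphic $f$, $\tau$ is the boundary value of $f$. For a Maass form it is Helgason's boundary distribution, with Poisson kernel $(y/|z-u|^2)^{1-k/2}$; see [Le, MS].

Wilton's bound ([I1, Theorem 5.3], [I2, Theorem 8.1]) and partial summation give, uniformly in $u$,
$$\sum_{|n|\le N}c_\gamma(n)e(nu/q)\ll N^{\sigma/2+\varepsilon}.\tag{3.4}$$

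### 3.2 The dissection

Put $\Xi=T/Y\gg1$. The sum $S(t)$ is the pairing of $\tau$ with the Fourier transform of $\xi^{-k/2+it}w(\xi/Y)$. By stationary phase, up to a negligible error,
$$S(t)=Y^{1-k/2}T^{-1/2}\big\langle\tau,\ W_t(x/\Xi)x^{-it}\big\rangle.$$
The functions $W_t$ are supported in a fixed compact subset of $(0,\infty)$ and have uniformly bounded derivatives.

Choose unimodular $\alpha_t$ with $\alpha_tS(t)=|S(t)|$, and put $F(x)=\sum_{t\in\mathcal T}\alpha_tW_t(x/\Xi)x^{-it}$. Then
$$RV\ll Y^{1-\sigma/2}T^{-1/2}|\langle\tau,F\rangle|,\qquad\int|F|^2dx\ll\Xi R.\tag{3.5}$$
The second bound follows by integration by parts, since $\mathcal T$ is $1$-separated.

Let $H\le T^{3/8}$ be a parameter, and put
$$K=T/H,\qquad B=(H/\Xi)^{1/2}.$$
Until Section 5, assume that $B$ exceeds a large constant $B_0$.

Take a smooth partition of unity $\chi_I(x)=\chi(B^2(x-x_I))$. Here $\chi\geq0$ is supported in $[-\frac14,\frac14]$, and the $x_I$ are irrational and spaced $1/(4B^2)$ apart. Only $O(H)$ indices $I$ meet the support of $F$, and we keep only those.

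Let $p_j/q_j$ be the convergents of $x_I$, with $(p_{-1},q_{-1})=(1,0)$. Take the largest $j\ge0$ with $q_{j-1}q_j\le B^2$. Define $\gamma_I\in SL_2(\mathbb Z)$ by
$$(b,d)=(p_j,q_j),\qquad(a,c)=(-1)^j(p_{j-1},q_{j-1}).$$
The basic properties of convergents give
$$|c|\le d\le B^2,\quad|c|d\le B^2,\quad\Big|x_I-\frac bd\Big|<B^{-2},\quad\frac1{2d}\le a-cx_I\le\frac1d.\tag{3.6}$$
Thus $b/d\asymp\Xi$, and each matrix arises from $O(1)$ indices.

Choose a constant $0<c_0\le1$ with $b/d\ge c_0$ for all $I$. Sort the indices into $O(\log T)$ **classes**, by fixing $\gamma_I\bmod q$ and a range $D\le d<(1+c_0)D$. Within a class put
$$\ell=\frac{D^2}{B^2},\qquad\theta=\frac{c\ell}d,\qquad\theta^*=\frac{a\ell}b=\theta+\frac\omega H,\qquad\omega=\frac{H\ell}{bd}.$$
Then $|\theta|\le1$ and $\omega\asymp1$. We record three facts.

**(a)** *Distinct values of $\theta$ are $\gg B^{-2}$ apart, and each is taken by $O(\Xi)$ indices.* Indeed, $\theta$ determines $(c,d)$, and hence $b\bmod d$. Consequently, for given $\theta_1$ there are $O(Hr)$ indices with $0<|\theta_2-\theta_1|\le r$.

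**(b)** *A class has $O(H\min(\ell,\ell^{-1}))$ indices.* The first bound counts the $O(\Xi D^2)$ fractions $b/d$. If $\ell\ge1$, then $0<|c|\le B^2/D$ and $|x_I-a/c|\le1/(|c|D)$. The number of indices is then
$$\ll\sum_{1\le c\le B^2/D}\Xi c\cdot\frac{B^2}{cD}\ll\frac H\ell.$$

**(c)** *Within a class, $\theta_1-\theta_2$ and $\theta_1^*-\theta_2^*$ never have strictly opposite signs.* Otherwise, after relabelling, $c_2/d_2$ lies strictly between the Farey neighbours $c_1/d_1$ and $a_1/b_1$. This forces $d_2\ge d_1+b_1\ge(1+c_0)D$, a contradiction.

### 3.3 Duality

If $x=\gamma_I(\ell v)$ lies in the support of $\chi_I$, then (3.6) gives $|v|\le20$ and $\frac45\le1+\theta v\le4$. Also
$$\gamma_I(\ell v)=\frac bd\cdot\frac{1+\theta^*v}{1+\theta v},\qquad\frac{dx}{dv}\asymp B^{-2}.$$

By (3.3), a class contributes $D^{k-2}\langle\tau_\gamma,E(\cdot/\ell)\rangle$ to $\langle\tau,F\rangle$, where $E=\sum_IE_I$ and
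$$E_I(v)=\Big(\frac{c\ell v+d}D\Big)^{k-2}(\chi_IF)(\gamma_I(\ell v))=\sum_{t\in\mathcal T}\alpha_tw_{t,I}(v)e^{-iK\psi(z,v)}.$$
The amplitudes $w_{t,I}$ include the factor $(b/d)^{-it}$ and have uniformly bounded derivatives. The phase is
$$\psi(z,v)=sH\log\frac{1+\theta^*v}{1+\theta v},\qquad z=(\theta,\omega,s),\quad s=t/T.$$
Put $A=s\omega\asymp1$. The function $\psi$ is smooth in $(z,v,1/H)$ up to $1/H=0$, where it equals $Av/(1+\theta v)$.

We have $E^{(j)}\ll RHK^j$ and $K/\ell=Y/D^2\ge1$. So the frequencies $|n|>T^\varepsilon K/\ell$ of $\tau_\gamma$ contribute negligibly. By (3.4) and the bounded support of $E$, the remaining frequencies contribute
$$\ll T^\varepsilon D^{\sigma-2}(Y/D^2)^{\sigma/2}\ell\,\|E\|_2.$$
Inserting this in (3.5) gives $RV\ll T^{1/2+\varepsilon}H^{-1}\|E\|_2$ for some class, which we now fix.

In $\|E\|_2^2$, the pairs with $\gamma_{I_1}=\gamma_{I_2}$ contribute
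$$\ll\sum_I\|E_I\|_2^2\ll B^2\int|F|^2\ll HR.$$
Hence
$$R^2V^2\ll T^\varepsilon\Big(\frac{RT}H+\frac T{H^2}|\Sigma|\Big),\tag{3.7}$$
where
$$\Sigma=\sum_{t_1,t_2\in\mathcal T}\alpha_{t_1}\overline{\alpha_{t_2}}\,\Sigma(t_1,t_2),\qquad\Sigma(t_1,t_2)=\sum_{\gamma_{I_1}\ne\gamma_{I_2}}G,$$
$$G=\int w_1\overline{w_2}\,e^{-iK\varphi}dv,\qquad w_i=w_{t_i,I_i},\qquad\varphi=\psi(z_1,v)-\psi(z_2,v).$$

## 4. Cancellation in the Gram matrix

Put $\Delta=|\theta_1-\theta_2|+|\theta_1^*-\theta_2^*|$. In this section $\Lambda$ denotes a small fixed positive power of $T$, whose exponent is chosen last.

**Lemma 6.**

(i) *We have $G\ll(K\Delta)^{-1/2}$, and $G$ is negligible unless $|A_1-A_2|\ll\Delta+T^\varepsilon/K$.*

(ii) *Let $U_1,U_2$ be possibly degenerate boxes in $z$-space of diameter $O(\Lambda^{-3})$. Suppose that $U_1\times U_2$ contains one of our pairs with $\Delta\ge\Lambda^{-1}$. Then one of the following holds.*

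* *$G$ is negligible for all our pairs in $U_1\times U_2$.*
* *Throughout $U_1\times U_2$, the phase $\varphi$ has a nondegenerate critical point. The critical value $\Phi(z_1,z_2)$ has derivatives of order $j$ bounded by $\Lambda^{O_j(1)}$, and*
$$G=K^{-1/2}\Big(C_*\,w_1(v_0)\overline{w_2(v_0)}\,e^{-iK\Phi(z_1,z_2)}+O(\Lambda^{-1/2})\Big).\tag{4.1}$$
*Here $v_0$ and $C_*\ll\Lambda^{1/2}$ depend only on the boxes.*

*Proof.* Work on the interval $\mathcal J$ where $|v|\le22$ and $1+\theta_iv\ge\frac12$ for $i=1,2$. Put
$$m_i=\frac{A_i}{(1+\theta_iv)(1+\theta_i^*v)}\asymp1,\qquad h=\log(m_1/m_2).$$
Then $\varphi'=m_2(e^h-1)$, and
$$-h'=\frac{\theta_1-\theta_2}{(1+\theta_1v)(1+\theta_2v)}+\frac{\theta_1^*-\theta_2^*}{(1+\theta_1^*v)(1+\theta_2^*v)}.$$
By (c), $|h'|\asymp\Delta$. In the variable $\int m_2\,dv$, the phase $\varphi$ therefore has second derivative of size $\asymp\Delta$, and (V1) gives the first claim.

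Next, $h=\log(A_1/A_2)+O(\Delta)$, and $\varphi^{(j)}\ll|A_1-A_2|+\Delta$ for $j\geq1$. Repeated integration by parts gives the second claim of (i).

For (ii), define $\mathcal J$ using the given pair. The bound $|h'|\gg\Lambda^{-1}$ persists throughout the boxes. Let $\mathcal J_0$ be the subinterval where $|v|\le21$ and $1+\theta_iv\ge\frac23$.

If, for the given pair, $h$ has no zero in $\mathcal J_0$, then $|\varphi'|\gg\Lambda^{-1}$ on the support of every $w_1\overline{w_2}$. In that case $G$ is negligible.

Otherwise $h$ has a zero $v_0\in\mathcal J_0$. It continues across the boxes as the unique zero $v_*=v_0+O(\Lambda^{-2})$ in $\mathcal J$. Implicit differentiation bounds the derivatives of $\Phi$. Stationary phase gives
$$G=e^{\pm i\pi/4}\Big(\frac{2\pi}{K|\varphi''(v_*)|}\Big)^{1/2}(w_1\overline{w_2})(v_*)\,e^{-iK\Phi}+O(\Lambda^{O(1)}K^{-1}).$$
Here $|\varphi''(v_*)|\gg\Lambda^{-1}$, and $\varphi''(v_*)$ varies by $O(\Lambda^{-2})$ across the boxes. This gives (4.1). ∎

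We also need the fact that
$$\det\big((i+j)!\big)\ne0\tag{4.2}$$
when $i,j$ run over the same finite set of nonnegative integers. This holds because the matrix is the Gram matrix of the monomials $x^i$ in $L^2((0,\infty),e^{-x}dx)$.

### 4.1 Cancellation over the matrices

**Proposition 7.** *For each $\eta>0$ there is $\delta_1>0$ such that, for $T^\eta\le H\le T^{3/8}$ and all $t_1,t_2\in\mathcal T$,*
$$\Sigma(t_1,t_2)\ll H^2K^{-1/2}T^{-\delta_1}.$$

*Proof.* Exponents $O(1)$ may depend on $\eta$. We first remove degenerate pairs, estimating them in absolute value.

Suppose that $\theta_1=\theta_2$, and put $\beta_i=b_i/d_i$. Then $\beta_2=\beta_1+j$ for an integer $j$ with $0<|j|\ll\Xi$, and
$$\Delta\asymp\frac{|j|}{\Xi H},\qquad\frac{A_1}{A_2}=\frac{t_1}{t_2}\Big(1+\frac j{\beta_1}\Big).$$
For fixed $\theta_1$ and $j$, the number $\beta_1$ lies in a translate of $\mathbb Z$. Lemma 6(i) leaves
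$$\ll1+\frac{\Xi^2}{|j|}\Big(\Delta+\frac{T^\varepsilon}K\Big)\ll T^\varepsilon\Big(1+\frac{H^2}K\Big)$$
values of $\beta_1$. These pairs therefore contribute
$$\ll T^\varepsilon B^2\Big(1+\frac{H^2}K\Big)\sum_{1\le j\ll\Xi}\Big(\frac{\Xi H}{Kj}\Big)^{1/2}\ll T^\varepsilon H^2K^{-1/2}\big(H^{-1/2}+T^{-1/16}\big),$$
which is acceptable.

By (a) and Lemma 6(i), the pairs with $0<|\theta_1-\theta_2|\le2/\Lambda$ contribute $O(H^2K^{-1/2}\Lambda^{-1/2})$. Likewise, for each $I_1$, the pairs with $\theta_2\ne\theta_1$ contribute $O(HK^{-1/2})$. By (b), we may therefore assume $\Lambda^{-1}\le\ell\le\Lambda$.

**Case 1: $\Xi\le H^{1/2}$.** Then $B\ge H^{1/4}$. Put $\rho=H^{-1/20}$.

For fixed $d$, a square of side $\rho$ in the $(\theta,\omega)$-plane confines $c$ to an interval of length $\rho d/\ell\le d$. It confines $b$ to an interval of length $O(\rho\Xi d)$. By completion and Weil's bound for Kloosterman sums, the congruence $bc\equiv-1\pmod d$ has
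$$\ll\rho^2\Xi d/\ell+\Xi d^{1/2+\varepsilon}$$
solutions in these intervals. Summing over $d$ gives $O(\rho^2H)$ indices. So, up to a constant factor, the measure $H^{-1}\sum_I\delta_{(\theta,\omega)}$ is $\rho$-spread.

Tile the plane by squares of side $\Lambda^{-3}$. Discard the pairs of squares on which $|\theta_1-\theta_2|$ or $|A_1-A_2|$ is somewhere at most $\Lambda^{-1}$. The first kind has already been estimated. The second kind contains $O(H^2/\Lambda)$ further pairs, each with $G\ll(\Lambda/K)^{1/2}$.

On the remaining pairs of squares apply Lemma 6(ii). When $1/H=0$, the critical point satisfies
$$\frac{\sqrt{A_1}}{1+\theta_1v}=\frac{\sqrt{A_2}}{1+\theta_2v}.$$
Solving this equation, and treating $1/H$ as one more parameter in the implicit function theorem, we find
$$\Phi=\frac{(\sqrt{A_1}-\sqrt{A_2})^2}{\theta_1-\theta_2}+O(\Lambda^{O(1)}H^{-1}).\tag{4.3}$$
The same error bound holds for any fixed number of derivatives.

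We have
$$\partial_{\theta_1}^i\partial_{\theta_2}^j(\theta_1-\theta_2)^{-1}=(-1)^i(i+j)!\,(\theta_1-\theta_2)^{-i-j-1}.$$
Taking $\theta$ as the first coordinate, (4.2) and (4.3) give $|\mathcal D_J\Phi|\gg\Lambda^{-2J}$.

Apply Corollary 4 with $\nu=2$, $X=K$, $\kappa=\eta/20$, and a fixed power of $\Lambda$ in place of $\Lambda$. There are $\Lambda^{O(1)}$ pairs of squares, so their total contribution is
$$\ll H^2K^{-1/2}\big(\Lambda^{-1/2}+\Lambda^{O(1)}K^{-\delta_0}\big).$$
This is acceptable when $\Lambda$ is a sufficiently small power of $T$.

**Case 2: $\Xi>H^{1/2}$.** Fix $\theta_1,\theta_2$ with $|\theta_1-\theta_2|>2/\Lambda$. There are $O(B^4)$ choices. Then $\beta_i=b_i/d_i\asymp\Xi$ lies in a translate of $\mathbb Z$, and $A_i$ is a constant multiple of $1/\beta_i$.

Cut both ranges into intervals of length $\Lambda^{-3}\Xi$ and apply Lemma 6(ii). We must bound sums
$$\sum_{\beta_1,\beta_2}u_1(\beta_1)u_2(\beta_2)e^{-iK\Phi},\qquad u_i\ll1.\tag{4.4}$$
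By (4.3), for each fixed $r\ge1$,
$$\Xi^{-r-1}\ll|\partial_{\beta_1}^r\partial_{\beta_2}\Phi|\ll\Lambda\Xi^{-r-1}.$$

Apply Cauchy–Schwarz in $\beta_1$, and estimate trivially the terms with $h=|\beta_2-\beta_2'|<\Xi^{1/2}$. For the other terms, the $r$th derivative of the phase in $\beta_1$ has size $\lambda_r=Kh\Xi^{-r-1}$, up to a factor $O(\Lambda)$.

Since $K\ge\Xi^{5/3}$ and $\Xi\ge T^{\eta/2}$, there is $r$ with $2\le r\ll1/\eta$ and $\Xi^{-3/2}<\lambda_r\le\Xi^{-1/2}$. By (V3), the sum over $\beta_1$ is $O(\Lambda\Xi^{1-2^{-r-1}})$.

Hence (4.4) is $O(\Lambda\Xi^{2-\eta'})$ for some $\eta'>0$ depending only on $\eta$. The total contribution is
$$\ll H^2K^{-1/2}\big(\Lambda^{-1/2}+\Lambda^{O(1)}\Xi^{-\eta'}\big),$$
which is again acceptable. ∎

### 4.2 Cancellation over the heights

Near $V=T^{1/4}$ we must take $H$ very small. The saving then comes from the set $\mathcal T$ itself.

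**Proposition 8.** *There are absolute $\eta_0,\delta_2>0$ such that $\Sigma\ll R_0^2T^{-1/2-\delta_2}$ whenever $H\le T^{\eta_0}$.*

*Proof.* Assume $H\le\Lambda^{1/10}$. Fix $I_1,I_2$ with distinct matrices $\gamma_1,\gamma_2$. By (a), and by the computation for $\theta_1=\theta_2$ above, $\Delta\gg H^{-2}$. Thus $G\ll HK^{-1/2}$ and $\Delta\ge\Lambda^{-1}$.

Cut the ranges of $s_1,s_2\in[1,2]$ into intervals of length $\Lambda^{-3}$, and apply Lemma 6(ii). To compute $\Phi$, write
$$g=\gamma_1\gamma_2^{-1}=\begin{pmatrix}a'&b'\\c'&d'\end{pmatrix},\qquad m=a'd'+b'c',\qquad y=\gamma_2(\ell v).$$
The integer $m$ is odd, and $|m|\le H^{O(1)}$.

Up to a linear function of $s_1,s_2$, the phase is $H(s_1\log(gy)-s_2\log y)$. Its critical point satisfies
$$s_1/s_2=a'c'y+m+b'd'/y.$$
Put $Q=s_1^2-2ms_1s_2+s_2^2$. Since $m^2-4a'b'c'd'=1$, we have $(a'c'y-b'd'/y)^2=Q/s_2^2$. Also $\partial_{s_2}\Phi=-H\log y+\text{const}$. Differentiating the critical point equation in $s_1$ now gives
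$$\partial_{s_1}\partial_{s_2}\Phi=\pm HQ^{-1/2}.$$

By induction, $Q^{1/2+i+j}\partial_{s_1}^i\partial_{s_2}^jQ^{-1/2}$ is a binary form of degree $i+j$ with integer coefficients. Hence
$$\mathcal D_J\Phi=\pm H^JQ^{-J/2-J(J-1)}\,\Pi(s_1,s_2),$$
where $\Pi$ is an integral binary form of degree $J(J-1)$.

Near $(1,0)$ we have $Q^{-1/2}=\sum_jP_j(m)s_2^js_1^{-j-1}$, where the $P_j$ are the Legendre polynomials. Therefore
$$\Pi(1,0)=\det\big((-1)^i(i+j)!\,P_j(m)\big)_{0\le i,j<J}.$$
The zeros of $P_j$ lie in $(-1,1)$, and $|m|\ge1$. By (4.2), $\Pi(1,0)$ is a nonzero integer. It follows that
$$|\Pi(s_1,s_2)|\ge\prod_l|s_1-\zeta_ls_2|$$
for certain complex numbers $\zeta_1,\dots,\zeta_{J(J-1)}$.

Discard the pairs of intervals on which some $|s_1-\zeta_ls_2|$ is somewhere at most $\Lambda^{-1}$. By (3.1), they contain $O(R_0^2/\Lambda)$ pairs $(t_1,t_2)$. On the other pairs of intervals, $|\mathcal D_J\Phi|\ge\Lambda^{-O(1)}$.

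By (3.1) again, the measure $R_0^{-1}\sum_{t\in\mathcal T}\delta_{t/T}$ is $T^{-1/40}$-spread. Corollary 4, with $\nu=1$, $X=K$ and $\kappa=1/40$, gives
$$\sum_{t_1,t_2}\alpha_{t_1}\overline{\alpha_{t_2}}\,G\ll R_0^2K^{-1/2}\big(H\Lambda^{-1}+\Lambda^{-1/2}+\Lambda^{O(1)}K^{-\delta_0}\big).$$
If $\Lambda$ is a sufficiently small absolute power of $T$, this is $\ll R_0^2K^{-1/2}\Lambda^{-1/2}$. Summing over the $O(H^2)$ pairs of indices gives $\Sigma\ll R_0^2T^{-1/2}\Lambda^{-1/4}$. ∎

## 5. Proof of Proposition 5

Put $\eta=\min(\eta_0,\delta_2/2,1/10)$. Let $\delta_1\le1/10$ be given by Proposition 7 for $\eta/2$.

If $V\le T^{1/4-\eta}$, then $R\le R_0\ll T^{2-4\eta}V^{-6}$, as required. Otherwise choose
$$H=\begin{cases}T^\eta&\text{if }T^{1/4-\eta}<V\le T^{1/4+\eta/8},\\ \min(V^4T^{-1+\delta_1},\,T^{3/8})&\text{if }V>T^{1/4+\eta/8}.\end{cases}$$
In both ranges $H\ge T^{\eta/2}$. We claim that
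$$R\ll T^\varepsilon\Big(\frac T{HV^2}+\frac{T^2}{HV^6}\Big).\tag{5.1}$$

If $B\le B_0$, then $Y\ll T/H$, and (5.1) follows from (3.2). So suppose that $B>B_0$.

In the first range, (3.7) and Proposition 8 give
$$R\ll T^\varepsilon\Big(\frac T{HV^2}+\frac{R_0T^{1/4-\delta_2/2}}{HV}\Big)\ll\frac{T^{1+\varepsilon}}{HV^2}.$$
In the second range, (3.7) and Proposition 7 give
$$R^2V^2\ll T^\varepsilon\big(RT/H+R^2(TH)^{1/2}T^{-\delta_1}\big).$$
Since $(TH)^{1/2}T^{-\delta_1}\le V^2T^{-\delta_1/2}$, the last term can be absorbed on the left. This proves (5.1).

The second term of (5.1) is at most $T^{2-\eta/2+\varepsilon}V^{-6}$. In the first range, so is the first term. If $H=V^4T^{-1+\delta_1}$, the first term equals $T^{2-\delta_1+\varepsilon}V^{-6}$. Finally, if $H=T^{3/8}$, then $V^4\ge T^{11/8-\delta_1}$, and (5.1) forces $R=0$ for large $T$.

This proves Proposition 5, and with it Theorem 1. ∎

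## 6. Proof of Theorem 2

Let $z$ lie in a fixed bounded fundamental domain. Let $\mathcal O(n)$ be the set of elements of reduced norm $n$, and put
$$M(n,r)=\#\{\alpha\in\mathcal O(n):\operatorname{dist}(\alpha z,z)\le r\}.$$

**Lemma 9.** *For $r\le1$ we have $M(n,r)\ll n^\varepsilon(1+r^{2/3}n)$, uniformly in $z$.*

*Proof.* Write $2\alpha=x+\xi$, where $x\in\mathbb Z$ and $\xi$ lies in the rank three lattice of trace zero elements of $\mathcal O$. Then
$$x^2+\operatorname{nr}(\xi)=4n,\qquad|x|,|\xi|\ll\sqrt n.$$
Moreover, $\xi$ is within $O(r\sqrt n)$ of the line $\mathfrak k_z$ tangent to the stabiliser of $z$. The norm is positive on this line.

For fixed $x$, these conditions place $\xi$ in $O(1)$ balls of radius $O(r\sqrt n)$. Fix once and for all an integral linear form whose kernel is a plane on which the norm is definite. Its value at $\xi$ has $O(1+r\sqrt n)$ possibilities. Each leaves a definite binary quadratic equation, which has $O(n^\varepsilon)$ solutions. Thus
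$$M(n,r)\ll n^\varepsilon(\sqrt n+rn).$$

Alternatively, if $\xi\neq0$, write $\xi=y\xi_0$ with $\xi_0$ primitive. Since $0<|\operatorname{nr}(\xi_0)|\ll n$, the equation $x^2+\operatorname{nr}(\xi_0)y^2=4n$ has $O(n^\varepsilon)$ solutions in our range. The lines $\mathbb R\xi_0$ with $|\xi_0|\asymp S$ make an angle $O(r\sqrt n/S)$ with $\mathfrak k_z$, and angles $\gg S^{-2}$ with one another. So there are $O((1+r\sqrt nS)^2)$ of them. Summing dyadically over $S\ll\sqrt n$ gives
$$M(n,r)\ll n^\varepsilon(1+rn)^2.$$

Use the first bound if $r\ge n^{-3/4}$, and the second otherwise. ∎

**The kernel.** Let $h_0\ge0$ be even, with $h_0(0)=1$ and with smooth Fourier transform of sufficiently small support. Put $h(t)=(h_0(t-T)+h_0(t+T))^2$. This function is nonnegative on the whole spectrum, including any exceptional part, and $h(T)\geq1$.

The corresponding point-pair invariant is
$$k(r)=\frac1{4\pi}\int P_{-1/2+it}(\cosh r)\,h(t)\,t\tanh(\pi t)\,dt,$$
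and it is supported in $r\le1$. The standard asymptotics of the Legendre function give $k(r)\ll T(1+Tr)^{-1/2}$. For $r\ge1/T$ they give
$$k(r)=T^{1/2}\sum_\pm a_\pm(r)e^{\pm iTr}+O(T^{-1/2}r^{-3/2}),\tag{6.1}$$
where $a_\pm\ll r^{-1/2}$ and $a_\pm'\ll r^{-3/2}$.

**The amplifier.** Let $T^{1/6}\le P\le T^{1/5}$, and let $\lambda(n)$ now denote the Hecke eigenvalues of $\phi$. Since $\lambda(p)^2-\lambda(p^2)=1$, there is $j\in\{1,2\}$ such that $|\lambda(p^j)|\ge\frac12$ for $\gg P/\log P$ primes $p\in[P,2P]$.

Let $\mathcal Z$ be the multiset of Hecke points $\alpha z$, where $\alpha\in\Gamma\backslash\mathcal O(p^j)$ and $p$ runs over these primes. Represent the points in the fundamental domain, and give each the sign $u(w)=\operatorname{sgn}\lambda(p^j)$. Put $N=P^{j+1}$. Then
$$\sum_{w\in\mathcal Z}u(w)\phi(w)=\phi(z)\sum_pp^{j/2}|\lambda(p^j)|.$$
The pre-trace formula and positivity give
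$$NP^{1-\varepsilon}|\phi(z)|^2\ll\mathcal S:=\sum_{w,w'\in\mathcal Z}\sum_{\gamma\in\Gamma}u(w)u(w')\,k(\operatorname{dist}(w,\gamma w')).\tag{6.2}$$

**Close pairs.** Again let $\Lambda$ be a small power of $T$. By the Hecke relations and Lemma 9, the number of terms of $\mathcal S$ with distance at most $r$ is
$$\ll\sum_{p,p'}\ \sum_{g\mid(p^j,p'^j)}g\,M\big((pp')^j/g^2,r\big)\ll T^\varepsilon(N+r^{2/3}N^2).$$
A dyadic summation shows that the terms with distance at most $2/\Lambda$ contribute, in absolute value,
$$\ll T^\varepsilon\big(TN+T^{1/2}N^2\Lambda^{-1/6}\big).\tag{6.3}$$

**The Hecke points are spread.** By Jacquet–Langlands and [KS], the normalised Hecke operator $T_n$, with $n=p^j$, has norm $O(n^{1/4})$ on the orthogonal complement of the constants.

Expand a smooth majorant of a ball of radius $\rho$ spectrally. Its $H^2$ norm is $O(\rho^{-1})$. By the Sobolev inequality, the ball contains $O(n\rho^2+n^{3/4}\rho^{-1})$ of the Hecke points belonging to $n$.

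Since $n\ge T^{1/6}$, it follows that $N^{-1}$ times counting measure on the lifts of $\mathcal Z$ is $T^{-1/72}$-spread, up to a constant factor, on any fixed compact subset of $\mathbb H$.

**The phase is nondegenerate.** Let $\Phi(x,y)=\operatorname{dist}(x_1+ix_2,\,y_1+iy_2)$. Take $J$ from Corollary 4 with $\nu=2$ and $\kappa=1/72$. Differentiating $\cosh\Phi=1+|x-y|^2/(2x_2y_2)$ shows that
$$\mathcal D_J\Phi=\frac{\Pi(x,y)}{(x_2y_2)^a(\sinh\Phi)^b},$$
where $\Pi$ is a fixed polynomial and $a,b\ge0$ are integers.

The polynomial $\Pi$ is not zero. Indeed, for $x_2=y_2=1$ and $x_1>y_1$ we have $\Phi=g(x_1-y_1)$, with $g(s)=2\operatorname{arsinh}(s/2)$. There $\mathcal D_J\Phi$ is, up to sign, the Wronskian of $g'',\dots,g^{(J+1)}$. If it vanished identically, $g''$ would satisfy a linear differential equation with constant coefficients and would be entire. But $g''$ is singular at $\pm2i$.

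**The remaining pairs.** Choose an absolute $C\ge1$ such that, in the compact region concerned, the set $\{|\Pi|\le2\Lambda^{-C}\}$ has volume $O(1/\Lambda)$. Tile both variables by squares of side $\Lambda^{-C-2}$. There are three kinds of pairs of squares.

* Pairs that come within distance $1/\Lambda$ are covered by (6.3).
* Other pairs that meet $\{|\Pi|\le\Lambda^{-C}\}$ contain $O(N^2/\Lambda)$ terms, because the points are spread. They contribute $O(T^{1/2}N^2\Lambda^{-1/2})$.
* On every remaining pair, $|\mathcal D_J\Phi|\gg\Lambda^{-C}$, and the derivatives of $\Phi$ of bounded order are at most $\Lambda^{O(1)}$. We replace $a_\pm$ in (6.1) by constants, with error $O(T^{1/2}\Lambda^{-1})$ per term. Corollary 4 with $X=T$ bounds the resulting sums by $\Lambda^{O(1)}N^2T^{1/2-\delta_0}$ in total.

Taking $\Lambda$ to be a sufficiently small power of $T$, we obtain
$$\mathcal S\ll T^\varepsilon\big(TN+T^{1/2-\delta_3}N^2\big)$$
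for an absolute $0<\delta_3\le1/10$. Since $N\le P^3$, (6.2) gives
$$|\phi(z)|^2\ll T^\varepsilon\big(T/P+T^{1/2-\delta_3}P^2\big).$$
With $P=T^{1/6+\delta_3/3}$ this becomes $|\phi(z)|\ll T^{5/12-\delta_3/6+\varepsilon}$. ∎
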